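\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\numberwithin{equation}{section}

\title[Global regularity for the Hastings--Levitov equation]{Global regularity for the subcritical Hastings--Levitov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Hastings--Levitov equation of planar Laplacian growth, the boundary of a cluster moves with normal speed $|\nabla G|^{\zeta-1}$, where $G$ is the Green function of the exterior. We prove that no singularities form in the whole subcritical range $\zeta<1$. Every smooth Jordan curve stays smooth and embedded until its capacity $R$ becomes infinite, and it approaches a circle with error $O(R^{\zeta-1})$. For $|\zeta|<1$ an arbitrary initial cluster becomes smooth instantly, with estimates independent of its shape. The main step is to generate a modulus of continuity for the direction of the normal, measured in an intrinsic distance of the moving domain.
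\end{abstract}

\maketitle

\section{Introduction}

Hastings and Levitov \cite{HL} introduced a family of planar growth models, built from iterated conformal maps, as an off-lattice version of dielectric breakdown \cite{NPW}. A real parameter $\zeta$ sets how the growth responds to harmonic measure, with $\zeta=2$ corresponding to diffusion-limited aggregation and $\zeta=1$ to the Eden model. They predicted a transition at $\zeta=1$ from round clusters to fractal ones, and proposed a deterministic equation for the limit of small particles.

To write it down, call $K\subset\C$ a \emph{hull} if it is compact and connected, has more than one point, and has connected complement. Let $\Delta=\{|z|>1\}$. There is a unique conformal map $\phi:\Delta\to\C\setminus K$ with $\phi(z)=Rz+O(1)$ at infinity and $R>0$, and $R$ is the capacity of $K$. The Hastings--Levitov equation for a family of hulls $K_t$ with maps $\phi_t$ is
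\begin{equation}\label{e:HL}
\partial_t\phi_t(z)=z\phi_t'(z)\,p_t(z),\qquad p_t(z)=\frac1{2\pi}\int_0^{2\pi}\frac{z+e^{i\theta}}{z-e^{i\theta}}\,|\phi_t'(e^{i\theta})|^{-\zeta}\,d\theta .
\end{equation}
It is called the LK($\zeta$) equation in \cite{NST}. In terms of the Green function $G_t=\log|\phi_t^{-1}|$, it says that $\partial K_t$ moves outward with normal speed
\begin{equation}\label{e:speed}
V=|\phi_t'|^{1-\zeta}=|\nabla G_t|^{\zeta-1}.
\end{equation}
The linearization about a growing disk has principal part $\partial_t+(1-\zeta)R^{-\zeta}(-\partial_\theta^2)^{1/2}$, so the problem is parabolic of order one exactly when $\zeta<1$. It is invariant under rigid motions and under the scaling $\phi_t\mapsto\lambda^{-1}\phi_{\lambda^\zeta t}$.

The particle models have been studied in \cite{CM,RZ,NT,JST}, among other works. Norris, Silvestri and Turner \cite{NST} proved that for $\zeta\le1$ a regularized model started from a disk follows the disk solution of \eqref{e:HL}, and they analyzed the linear stability of that solution. Much less is known about the equation itself, apart from the explicit case $\zeta=0$, where $\phi_t(z)=\phi_0(e^tz)$, and the Hele-Shaw case $\zeta=2$. The lack of a theory is pointed out in \cite[Section 1.3]{NST}, following Sola, and it is suggested there that existence, uniqueness and stability may hold for $\zeta\le 1$. The general result recorded there, due to McEnteggart, is short time existence and uniqueness for analytic data.

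There is a large regularity theory for the related Hele-Shaw flows in which the harmonic phase expands. For instance, star-shaped domains give global solutions \cite{GPV}, boundaries with small Lipschitz constant are regularized \cite{CJK}, and for nonlinear speed laws a graph which remains $C^{1,\mathrm{Dini}}$ is $C^{1,\gamma}$ \cite{AS}. Some geometric assumption is needed for those flows, since different parts of the boundary can collide. We show that \eqref{e:HL} needs none.

A hull is \emph{smooth} if it is bounded by a $C^\infty$ Jordan curve, or equivalently if $\phi$ extends smoothly and injectively to $\overline\Delta$ with $\phi'\ne0$. A solution is \emph{classical} on a time interval if every $K_t$ is smooth and $\phi$ is $C^\infty$ in $(t,z)$ up to $\partial\Delta$.

\begin{theorem}\label{t:main}
Let $\zeta<1$ and let $K_0$ be a smooth hull. Then there are $T_*\in(0,\infty]$ and a unique classical solution of \eqref{e:HL} on $[0,T_*)$ starting from $K_0$ such that $R(t)\to\infty$ as $t\to T_*$. We have $T_*=\infty$ if and only if $\zeta\ge0$. Moreover there is a point $a_\infty\in\C$ such that for every $n$
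\begin{equation}\label{e:round}
\|\phi_t(z)-R(t)z-a_\infty\|_{C^n(\partial\Delta)}=O\big(R(t)^{\zeta-1}\big)\qquad\text{as }t\to T_*.
\end{equation}
\end{theorem}

\begin{theorem}\label{t:rough}
Let $|\zeta|<1$ and let $K_0$ be any hull. Then the conclusions of Theorem \ref{t:main} hold for solutions which are classical on $(0,T_*)$ and satisfy $\phi_t\to\phi_0$ locally uniformly in $\Delta$ as $t\to0$. There is $T_0=T_0(\zeta)>0$ such that, if $R(0)=1$, then
\begin{equation}\label{e:universal}
\|\log\phi_t'\|_{C^n(\partial\Delta)}\le C(\zeta,n,t),\qquad 0<t\le T_0,
\end{equation}
with constants independent of $K_0$.
\end{theorem}

For $\zeta<0$ even a disk reaches infinite size in finite time. In the time variable $\log R$ the solution is always global. The range in Theorem \ref{t:main} is sharp: at $\zeta=1$ we have $V=1$, and the curvature of every smooth nonconvex hull blows up in finite time. The error in \eqref{e:round} is absolute, not relative to the size of the cluster, and its exponent is that of the slowest decaying mode of the linearized equation. We do not treat rough data for $\zeta\le-1$, or the convergence of the particle models.

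The difficulty is to bound $|\phi'|$ from above, which rules out inward corners, closing necks and collapsing fjords. For $0<\zeta<1$ the equation for $\log|\phi'|$ has no maximum principle from above. We work instead with the angle $k$ between the normal and the radial direction. It is bounded, and it solves a critical drift-diffusion equation whose coefficients are exponentials of a singular integral of $k$. We show that $k$ acquires a H\"older modulus of continuity, using the breakthrough argument of Kiselev, Nazarov and Volberg \cite{KNV}. Time dependent moduli were used in \cite{Kiselev}. We take one that is a function of distance divided by time, as Cameron \cite{Cameron} did for the slope in the Muskat problem, where the diffusion also depends on the solution.

In our case the diffusion coefficient has no a priori lower bound, and the drift is not controlled in the conformal parameter. Two observations get around this. First, we measure the modulus in a distance intrinsic to the moving domain. Since that domain shrinks, the distance between two boundary points can only decrease through the motion of those two points. Second, the distortion of the conformal map near each of the two points is controlled by the dissipation at that same point. No graph or star-shape condition is needed for either.

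Section \ref{s:eq} derives the equation for $k$ and states the modulus estimate. Section \ref{s:break} reduces that estimate to a main technical lemma, which is proved in Sections \ref{s:diff} and \ref{s:ineq}. In Section \ref{s:conf} we turn the modulus into bounds for all derivatives of $\phi$. Sections \ref{s:smooth} and \ref{s:rough} construct the solutions for smooth and rough data, and Section \ref{s:circle} proves \eqref{e:round}. The appendices contain the local theory and the comparison principle, and they use only the formulas of Section \ref{s:eq}.

\section{Equation for the Angle}\label{s:eq}

From now on $\zeta<1$. We write $z=e^{-iw}$ with $w$ in the closure of the upper half plane $\HH$, so that functions on $\partial\Delta$ become $2\pi$-periodic functions of $x\in\R$. Let $\langle f\rangle$ be the mean of $f$, let $\delta_sf(x)=f(x+s)-f(x)$, and let $H$ be the periodic Hilbert transform, with $H\cos=\sin$. Put
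\[
\Lambda f(x)=H\partial_xf(x)=-\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\delta_sf(x)}{s^2}\,ds .
\]
Let $\mathcal A$ be the class of bounded $2\pi$-periodic holomorphic functions on $\HH$ that are smooth up to $\R$. If $f+ig\in\mathcal A$, then $\partial_xg=\Lambda f$ and $\partial_xf=-\Lambda g$ on $\R$.

Consider a classical solution. It is constant along the curves $\dot Z=-Zp_t(Z)$. Since $\re p_t>0$, these curves move away from the unit circle when followed backward in time. Hence
\begin{equation}\label{e:sub}
\phi_t=\phi_s\circ Z_{s,t}\quad\text{for }s<t,\qquad\text{with } Z_{s,t}:\overline\Delta\to\Delta\ \text{injective}.
\end{equation}
In particular $K_s\subset\inte K_t$.

Let $L(w)=\log\phi'(e^{-iw})\in\mathcal A$, with $L(i\infty)=\log R$. On $\R$ write
\[
L=h+ib,\qquad \mu=e^{-\zeta h},\qquad u=H\mu,\qquad D_t=\partial_t+u\,\partial_x .
\]
The function $P(w)=ip(e^{-iw})$ has boundary values $-u+i\mu$, and \eqref{e:HL} says that $\Phi(w)=\phi(e^{-iw})$ solves $\partial_t\Phi=P\Phi'$. As $\log\Phi'=L-iw+\mathrm{const}$, this gives
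\begin{equation}\label{e:L}
\partial_tL=P(L'-i)+P'.
\end{equation}
Taking real and imaginary parts on $\R$, and the value at $i\infty$, we find
\begin{equation}\label{e:h}
D_th=\mu-\mu\Lambda h-\Lambda\mu,\qquad D_tb=-(1-\zeta)\mu\Lambda b+u,\qquad \frac d{dt}\log R=\langle\mu\rangle .
\end{equation}

Suppose that $0$ is an interior point of the hulls, and pass to logarithmic coordinates:
\[
\Psi(w)=i\log\Phi(w)=w+i\log\frac{\phi(z)}z,\qquad \ell=\log\Psi'=\log\frac{z\phi'(z)}{\phi(z)},\qquad k=\im\ell .
\]
The branches are chosen so that $\Psi-w\to i\log R$ and $\ell\to0$ at $i\infty$. Both $\Psi-w$ and $\ell$ belong to $\mathcal A$. The map $\Psi$ is a homeomorphism of $\overline\HH$ onto the closed set
\[
\Omega_t=\{\xi\in\C:\ e^{-i\xi}\notin\inte K_t\},
\]
and these sets decrease in time. On $\R$, the function $k$ is a continuous branch of the angle from the radial direction to the outer normal, and
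\begin{equation}\label{e:relations}
\im\Psi=\log|\phi|,\qquad h=\re\ell+\im\Psi,\qquad k=b+\re\Psi-x .
\end{equation}
Since $\partial_t\Psi=P\Psi'$, we have $D_t\Psi=i\mu\Psi'$ on $\R$. So boundary points of $\Omega_t$ move with speed
\[
W=\mu|\Psi'|=|\phi'|^{1-\zeta}/|\phi| .
\]
Also $\partial_t\ell=P\ell'+P'$, whose imaginary part reads $D_tk=\mu\,\partial_x\re\ell+\partial_x\mu$. By \eqref{e:relations}, $\partial_x\mu=-\zeta\mu(\partial_x\re\ell+|\Psi'|\sin k)$. Therefore
\begin{equation}\label{e:k}
D_tk=-(1-\zeta)\mu\Lambda k-\zeta W\sin k .
\end{equation}

Let $A\ge1$. We call a classical solution \emph{$A$-controlled} on a time interval if $0\in\inte K_t$ and
\begin{equation}\label{e:control}
A^{-1}\le|\phi|\le A,\qquad |\phi'|\ge A^{-1},\qquad \mu\le A,\qquad |k|\le A
\end{equation}
on the boundary throughout that interval. For $\zeta\ge0$ these conditions contain no upper bound on $|\phi'|$. They will be verified in Sections \ref{s:smooth}--\ref{s:circle}.

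For $x,y\in\R$, define the inner diameter (or Mazurkiewicz) distance
\[
d_0(t;x,y)=\inf\{\diam\Sigma:\ \Sigma\subset\Omega_t\text{ is a continuum containing }\Psi_t(x),\Psi_t(y)\},
\]
where a continuum is a compact connected set. Our basic estimate is the following.

\begin{proposition}\label{p:modulus}
There are $\gamma\in(0,1/4]$ and $C$, depending only on $\zeta$ and $A$, such that every $A$-controlled solution on $[0,T]$, $T\le1$, satisfies
\begin{equation}\label{e:modulus}
|k(t,x)-k(t,y)|\le C\left(\frac{d_0(t;x,y)}{t}\right)^\gamma,\qquad 0<t\le T,\quad x,y\in\R .
\end{equation}
\end{proposition}

In Sections \ref{s:break}--\ref{s:ineq} we fix such a solution. The positive constants $c,C$ there depend only on $\zeta$ and $A$. In particular they do not depend on $\gamma\in(0,1/4]$, which is chosen last.

\section{Breakthrough Scenario}\label{s:break}

The distance $d_0$ is not regular enough to serve as a barrier, so we replace it by an equivalent one. Say that a closed disk $\overline B(\eta,r)$, $r>0$, is \emph{admissible} for $(x,y)$ at time $t$ if some continuum in $\Omega_t\cap\overline B(\eta,r)$ contains $\Psi_t(x)$ and $\Psi_t(y)$. Set
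\begin{equation}\label{e:d}
d(t;x,y)=\inf\left\{r+\frac{4S}r:\ \overline B(\eta,r)\text{ admissible}\right\},\qquad S=|\Psi_t(x)-\eta|^2+|\Psi_t(y)-\eta|^2 .
\end{equation}
An admissible disk has $2r\ge d_0$. Conversely, a continuum $\Sigma$ as in the definition of $d_0$ lies in $\overline B(\Psi_t(x),\diam\Sigma)$. Thus
\begin{equation}\label{e:equiv}
d_0/2\le d\le5d_0 .
\end{equation}
A bounded sequence of continua in $\overline\HH$ has a subsequence converging to a continuum in the Hausdorff metric. Applying this to preimages under $\Psi_t$, we see that for $x\neq y$ the infimum in \eqref{e:d} is attained and $d$ is lower semicontinuous in $(t,x,y)$.

By \eqref{e:equiv}, Proposition \ref{p:modulus} amounts to a bound for
\[
M=\sup_{0<t\le T,\ x\ne y}\ \frac{t^\gamma\,(k(t,x)-k(t,y))}{d(t;x,y)^\gamma}.
\]
We may assume $M>0$. The solution is classical on $[0,T]$, so $|\Psi_t(x)-\Psi_t(y)|/|x-y|$ has a positive lower bound. Hence the quotient defining $M$ is at most a (solution dependent) multiple of $t^\gamma\min\{|x-y|^{1-\gamma},|x-y|^{-\gamma}\}$. By periodicity and semicontinuity, $M$ is attained at some time $t_0>0$ and some pair $x\ne y$.

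Fix these, together with a disk $\overline B(\eta,r)$ that attains \eqref{e:d}. Unless stated otherwise, everything is now evaluated at time $t_0$. Write
\[
m=k(x)-k(y)\in(0,2A],\qquad d=d(x,y).
\]
Enlarging the radius preserves admissibility, so minimality forces $r^2\ge4S$. Therefore
\begin{equation}\label{e:inside}
|\Psi(x)-\eta|\le r/2,\qquad|\Psi(y)-\eta|\le r/2,\qquad r\le d\le 2r.
\end{equation}
The maximality of $M$ gives, for all $s\in\R$,
\begin{equation}\label{e:touch}
m+\delta_sk(x)\le m\left(\frac{d(x+s,y)}d\right)^\gamma,\qquad m-\delta_sk(y)\le m\left(\frac{d(x,y+s)}d\right)^\gamma .
\end{equation}
Varying the time gives the next lemma, in which the drift $u$ has disappeared from the right hand side.

\begin{lemma}\label{l:drift}
Let $\mathcal W=W(x)+W(y)$. Then
\[
D_tk(x)-D_tk(y)\ge-\gamma m\left(\frac{4\mathcal W}r+\frac1{t_0}\right).
\]
\end{lemma}

\begin{proof}
Let $x(t),y(t)$ be the trajectories of $u$ that pass through $x,y$ at time $t_0$, and let $S(t)$ be the corresponding quantity in \eqref{e:d}, with $\eta$ fixed. Take $t<t_0$ close to $t_0$. By \eqref{e:inside}, and because the sets $\Omega_s$ decrease, the paths $\Psi_s(x(s))$ and $\Psi_s(y(s))$, $t\le s\le t_0$, lie in $\Omega_t\cap\overline B(\eta,r)$. So does the continuum that joins their endpoints at time $t_0$. The same disk is therefore admissible for $(x(t),y(t))$ at time $t$, and
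\[
k(t,x(t))-k(t,y(t))\le Mt^{-\gamma}\big(r+4S(t)/r\big)^\gamma,
\]
with equality at $t_0$. Differentiating from the left,
\[
D_tk(x)-D_tk(y)\ge\gamma m\left(\frac{4S'(t_0)}{rd}-\frac1{t_0}\right).
\]
Finally $|S'(t_0)|\le r\mathcal W$ and $d\ge r$ by \eqref{e:inside}.
\end{proof}

Our main technical lemma is an inequality in the opposite direction.

\begin{lemma}\label{l:main}
There are $c_0,\gamma_0>0$, depending only on $\zeta$ and $A$, such that for $\gamma\le\gamma_0$
\[
D_tk(x)-D_tk(y)\le-c_0\frac{m\mathcal W}r+|\zeta|\mathcal W .
\]
\end{lemma}

\section{Bounds on the Diffusion}\label{s:diff}

To use \eqref{e:touch} we must compare the parameter $s$ with distances in $\Omega_{t_0}$. We do this with the local Dirichlet integral of $k$. Let $\Gamma_s$ be the broken line with vertices $x$, $x+(s+i|s|)/2$ and $x+s$.

\begin{lemma}\label{l:dirichlet}
Let $F\in\mathcal A$, let $x$ be any real number, and put
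\[
I=\int_\R\frac{(\im\delta_sF(x))^2}{s^2}\,ds,\qquad N(s)=\max_{w\in\Gamma_s}|F(w)-F(x)| .
\]
Then, for $w\in\HH$ and with an absolute constant $C$,
\[
\int_\R\frac{(\re\delta_sF(x))^2}{s^2}\,ds=I,\qquad |F(w)-F(x)|^2\le\frac{|w-x|^2}{\im w}\,I,\qquad\int_\R\frac{N(s)^2}{s^2}\,ds\le CI .
\]
\end{lemma}

\begin{proof}
The function $f(w)=(F(x+w)-F(x))/w$ is bounded and $O(1/|w|)$, so it lies in the Hardy space $H^2(\HH)$. Its real and imaginary parts then have equal $L^2(\R)$ norms, which is the first claim. The second follows from the Cauchy estimate $|f(w)|^2\le\|f\|_2^2/(4\pi\im w)$.

For the third, let $f^*(s)=\sup\{|f(w)|:|\re w-s|\le\im w\}$. The nontangential maximal theorem \cite[Chapter II]{Garnett} gives $\|f^*\|_2^2\le CI$. Take $s>0$, the other case being symmetric. On the second segment of $\Gamma_s-x$ we have $|wf(w)|\le sf^*(s)$. A point $w=\tau(1+i)$ of the first segment satisfies $|f(w)|\le f^*(s')$ for all $s'\in[0,2\tau]$, so $|wf(w)|\le\int_0^sf^*$. Hence
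\[
\frac{N(s)}s\le f^*(s)+\frac1s\int_0^sf^*,
\]
and Hardy's inequality finishes the proof.
\end{proof}

Return to the extremal pair. Let $I(x)$ be the integral above for $F=\ell$, and define the truncated dissipation
\[
J(x)=\int_\R\frac{(\delta_sk(x))^2}{m+|\delta_sk(x)|}\,\frac{ds}{s^2}.
\]
Define $I(y)$ and $J(y)$ in the same way. Since $|k|\le A$, we have $I\le4AJ$ at both points. The quantity $J$ plays the part of the quadratic dissipation term in \cite{CV}.

\begin{lemma}\label{l:diffusion}
If $\gamma$ is small enough, depending only on $A$, then
\[
-\pi\Lambda k(x)\le-\frac12J(x)+C\gamma m\frac{|\Psi'(x)|}r,\qquad \pi\Lambda k(y)\le-\frac12J(y)+C\gamma m\frac{|\Psi'(y)|}r .
\]
\end{lemma}

\begin{proof}
We prove the first inequality. The second is proved in the same way from the second half of \eqref{e:touch}. Write $\kappa=\delta_sk(x)$ and $q=s|\Psi'(x)|/r$, and let $N=N(s)$ be as in Lemma \ref{l:dirichlet} with $F=\ell$. The function
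\[
\Theta(v)=v+\frac{v^2}{m+|v|}
\]
is increasing on $\R$, and it satisfies $\Theta(v)\le v+v^2/m$ and $\Theta(v)\le2v_+$. We claim that there is a number $\beta\in[-4,4]$, independent of $s$, such that for all $s$
\begin{equation}\label{e:claim}
\Theta(\kappa)\le\gamma m\beta q\,\mathbf 1_{\{|q|\le1/10\}}+C\gamma m\min\{q^2,|q|^{1/2}\}+C\gamma N^2 .
\end{equation}
Since $\Psi'=\Psi'(x)e^{\ell-\ell(x)}$ and $\Gamma_s$ has length $\sqrt2|s|$,
\begin{equation}\label{e:length}
\operatorname{length}\Psi(\Gamma_s)\le\sqrt2\,|q|re^N,\qquad|\delta_s\Psi(x)-s\Psi'(x)|\le\sqrt2\,|q|r(e^N-1).
\end{equation}
Combining the first bound with \eqref{e:equiv} and the triangle inequality for $d_0$ gives
\begin{equation}\label{e:far}
d(x+s,y)\le10(1+|q|)e^Nd .
\end{equation}
We will also use that $X^\gamma-1\le2\gamma X^{1/2}$ for $X\ge1$.

\emph{Case 1: $N\le1$ and $|q|\le1/10$.} The curve $\Psi(\Gamma_s)$ has length less than $r/2$. By \eqref{e:inside} it stays in $\overline B(\eta,r)$, so this disk is admissible for $(x+s,y)$. Thus
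\[
\frac{d(x+s,y)-d}{d}\le\frac4{rd}\Big(2\re\big[\overline{(\Psi(x)-\eta)}\,\delta_s\Psi(x)\big]+|\delta_s\Psi(x)|^2\Big)\le\beta q+C(q^2+N^2),
\]
where we used \eqref{e:inside} and \eqref{e:length}, and
\[
\beta=\frac{8}{d\,|\Psi'(x)|}\re\big[\overline{(\Psi(x)-\eta)}\,\Psi'(x)\big]\in[-4,4].
\]
By \eqref{e:touch} and the concavity of $X^\gamma$, we get $\kappa\le v:=\gamma m(\beta q+C(q^2+N^2))$. So $\Theta(\kappa)\le v+v^2/m$, which gives \eqref{e:claim} because $m\le2A$.

\emph{Case 2: $N\le1$ and $|q|>1/10$.} By \eqref{e:touch} and \eqref{e:far}, $\kappa\le C\gamma m|q|^{1/2}$. This gives \eqref{e:claim}.

\emph{Case 3: $N>1$.} By \eqref{e:touch} and \eqref{e:far}, $(m+\kappa)e^{-\gamma N}\le m(10+10|q|)^\gamma$. If $\kappa>0$, we use $e^{-\gamma N}\ge1-\gamma N$ and $m+\kappa\le2A$. In all cases we obtain
\[
\kappa_+\le7\gamma m(1+|q|)^{1/2}+2A\gamma N .
\]
Here $\gamma m\le2A\gamma N^2$, so every bounded multiple of $\gamma m$ is absorbed by the last term of \eqref{e:claim}. This proves the claim.

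Now integrate \eqref{e:claim} against $ds/s^2$ in the principal value sense. The odd term drops out, and Lemma \ref{l:dirichlet} yields
\[
-\pi\Lambda k(x)+J(x)\le C\gamma m\frac{|\Psi'(x)|}r+C\gamma I(x).
\]
As $I(x)\le4AJ(x)$, the last term is at most $J(x)/2$ when $\gamma$ is small.
\end{proof}

\section{Modulus Inequality}\label{s:ineq}

It remains to show that the dissipation is large compared to the errors in Lemma \ref{l:diffusion}. We use the Gehring--Hayman theorem in the following form \cite[Theorem 4.20]{Pommerenke}. If $f$ is univalent on $\HH$, if $\sigma$ is the hyperbolic geodesic between two boundary points, and if $\sigma'$ is any other curve in $\HH$ between them, then $\diam f(\sigma)\le C\diam f(\sigma')$ with an absolute constant.

\begin{lemma}\label{l:lower}
We have
\[
J(x)+J(y)\ge\frac{cm}r\max\{|\Psi'(x)|,|\Psi'(y)|\}.
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $|\Psi'(x)|$. At every point between $x$ and $y$, the value of $k$ differs by at least $m/2$ from $k(x)$ or from $k(y)$. Hence $J(x)+J(y)\ge m/(6|x-y|)$. Also $J(x)\ge I(x)/(4A)\ge mI(x)/(8A^2)$. So
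\begin{equation}\label{e:tau}
J(x)+J(y)\ge\frac{cm}\tau,\qquad\text{where }\tau=\min\{|x-y|,\,1/I(x)\}.
\end{equation}

Let $\sigma\subset\HH$ be the semicircle from $x$ to $y$, and let $w\in\sigma$ be the point with $|w-x|=\tau/2$. Then $\im w\ge\tau/4$, so Lemma \ref{l:dirichlet} gives $|\ell(w)-\ell(x)|\le1$. By Koebe's quarter theorem on the disk $B(w,\im w)$,
\[
\tau|\Psi'(x)|\le4e\,(\im w)|\Psi'(w)|\le16e\,|\Psi(w)-\Psi(x)|\le16e\diam\Psi(\sigma).
\]
There is a continuum in $\overline\HH$ containing $x$ and $y$ whose image lies in $\overline B(\eta,r)$. Every neighborhood of it contains a curve in $\HH$ from $x$ to $y$. The Gehring--Hayman theorem therefore gives $\diam\Psi(\sigma)\le Cr$. So $1/\tau\ge c|\Psi'(x)|/r$, and \eqref{e:tau} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:main}]
By \eqref{e:k} and Lemma \ref{l:diffusion},
\[
D_tk(x)-D_tk(y)\le-\frac{1-\zeta}{2\pi}\big(\mu(x)J(x)+\mu(y)J(y)\big)+C\gamma\frac{m\mathcal W}r+|\zeta|\mathcal W .
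\]
The right hand side is symmetric in $x$ and $y$, so to estimate it we may suppose $h(x)\ge h(y)$. Then $W(y)\le A^2W(x)$. If $\zeta\ge0$ we also have $\mu(y)\ge\mu(x)$. If $\zeta<0$, then \eqref{e:control} gives $A^\zeta\le\mu\le A$. In both cases $\mu(y)\ge c\mu(x)$, and by Lemma \ref{l:lower}
\[
\mu(x)J(x)+\mu(y)J(y)\ge\frac{cm}r\,\mu(x)|\Psi'(x)|=\frac{cmW(x)}r\ge\frac{c\,m\mathcal W}{(1+A^2)r} .
\]
The lemma follows once $\gamma$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:modulus}]
Take $\gamma=\min\{\gamma_0,c_0/8,1/4\}$. Lemmas \ref{l:drift} and \ref{l:main} give
\[
\frac{c_0}2\,\frac mr\le|\zeta|+\frac m{t_0\mathcal W}.
\]
Since $\mathcal W\ge A^{\zeta-2}$, $m\le2A$ and $t_0\le1$, it follows that $mt_0/r\le C$. Hence
\[
M=m(t_0/d)^\gamma\le m^{1-\gamma}(mt_0/r)^\gamma\le C. \qedhere
\]
\end{proof}

\section{Regularity of the Conformal Map}\label{s:conf}

We now return from the distance $d_0$ to the conformal parameter.

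\begin{proposition}\label{p:apriori}
Consider an $A$-controlled solution on $[0,T]$, and let $0<t_1\le T\le1$. Then for every $n$,
\[
\sup_{t_1\le t\le T}\|h(t)\|_{C^n}\le C(\zeta,A,n,t_1).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:energy}, it is enough to bound $\|h(t)\|_{C^{\gamma/2}}$ for $t\in[t_1/2,T]$. Fix such a time. Constants may now depend on $t_1$. Put $\rho(w)=(\im w)|\Psi'(w)|$. We first show that
\begin{equation}\label{e:interior}
(\im w)|\ell'(w)|\le C_1\rho(w)^\gamma,\qquad w\in\HH .
\end{equation}
Let $\chi$ be a M\"obius map of the unit disk onto $\HH$ with $\chi(0)=w$, so that $|\chi'(0)|=2\im w$. The function $f=(\Psi\circ\chi-\Psi(w))/(\Psi\circ\chi)'(0)$ is univalent, with $f(0)=0$ and $f'(0)=1$. Such functions are uniformly bounded in the Hardy space of exponent $1/4$, by Prawitz's theorem \cite[Chapter 2]{Duren}. By the maximal theorem \cite[Chapter II]{Garnett}, $f^\#(\theta)=\sup_{0<s<1}|f(se^{i\theta})|$ satisfies $\int_0^{2\pi}(f^\#)^{1/4}\,d\theta\le C$. Joining two boundary points through $w$ along radii, we find
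\[
d_0\big(\chi(e^{i\theta}),\chi(e^{i\theta'})\big)\le4\rho(w)\big(f^\#(\theta)+f^\#(\theta')\big).
\]
The Schwarz formula and \eqref{e:modulus} now give
\[
|(\ell\circ\chi)'(0)|\le C\iint\big|k(\chi(e^{i\theta}))-k(\chi(e^{i\theta'}))\big|\,d\theta\,d\theta'\le C\rho(w)^\gamma,
\]
which is \eqref{e:interior}.

Define $\rho_0$ by $C_1\rho_0^\gamma=1/2$, and fix $x\in\R$. The image under $\Psi$ of $(x-\pi,x+\pi)\times(0,1)$ lies in the strip $|\im\xi|\le1+\log A$ and is disjoint from its translates by nonzero multiples of $2\pi$. So its area is at most $4\pi(1+\log A)$. The disks $B(x+i4^{-j},4^{-j}/2)$, $j\ge1$, are disjoint, and their images have area at least $\frac\pi4\rho(x+i4^{-j})^2$. Hence there is $\tau_0>0$, depending only on $A$ and $\rho_0$, such that $\rho(x+i\tau_x)<\rho_0$ for some $\tau_x\in[\tau_0,1]$.

Wherever $\rho(x+i\tau)\le\rho_0$, the bound \eqref{e:interior} gives
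\[
\tau\,\partial_\tau\log\rho(x+i\tau)\ge1-\tau|\ell'(x+i\tau)|\ge\tfrac12 .
\]
Following the vertical line down from $\tau_x$, we conclude that $\rho(x+i\tau)\le\rho_0(\tau/\tau_0)^{1/2}$ for all $\tau\le\tau_0$. Inserting this in \eqref{e:interior},
\[
|\ell'(x+i\tau)|\le C\tau^{\gamma/2-1},\qquad x\in\R,\quad0<\tau\le\tau_0 .
\]
Integration along $\Gamma_s$ gives $|\delta_s\ell(x)|\le C|s|^{\gamma/2}$ for $|s|\le\tau_0$. Since $\langle\ell\rangle=0$, we obtain $\|\ell\|_{C^{\gamma/2}(\R)}\le C$. In particular $\Psi'$ is bounded, and \eqref{e:relations} gives the required bound on $h$.
\end{proof}

\section{Smooth Initial Data}\label{s:smooth}

We will use the following standard fact without further comment. If $f(t,x)$ is smooth and periodic in $x$, then $\max_xf$ is locally Lipschitz, and at almost every time its derivative equals $D_tf$ at each point of maximum. The same holds for minima.

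\begin{lemma}[Maximum principles]\label{l:max}
Consider a classical solution on $[0,T]$ with $0\in\inte K_0$.
\begin{enumerate}
\item[(a)] The function $\min h$ is nondecreasing. If $\zeta\ge0$, so is $\min h-\log R$.
\item[(b)] If $\zeta<0$, then $\max\{2,\max h-\log R\}$ is nonincreasing, and
\[
\max\mu(t)\le\max\big\{(|\zeta|t)^{-1},\,(e^4R(t))^{|\zeta|}\big\}.
\]
\item[(c)] If $j$ is a positive integer and $|k|\le\pi j$ at time $0$, then $|k|\le\pi j$ on $[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first equation in \eqref{e:h} can be written as
\begin{equation}\label{e:hint}
D_th=\mu+\frac\mu\pi\,\mathrm{p.v.}\!\int_\R\big(\delta_sh+e^{-\zeta\delta_sh}-1\big)\frac{ds}{s^2}\ \ge\ \mu-(1-\zeta)\mu\Lambda h .
\end{equation}
So $D_th\ge\mu$ at a minimum of $h$. If $\zeta\ge0$, then $\mu\ge\langle\mu\rangle$ at that point. This proves (a).

Let $\zeta<0$. At a maximum of $h$ we have $\delta_sh\le0$ and $e^{-\zeta\delta_sh}\le1$. Since $\sum_{j\in\mathbb Z}(s+2\pi j)^{-2}\ge1/4$ and $\langle h\rangle=\log R$, we get there
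\[
D_th\le\mu\big(1-\tfrac12(h-\log R)\big).
\]
As $R$ increases, the first part of (b) follows. We also see that $U=\max\mu$ satisfies $U'\le-|\zeta|U^2$ whenever $U>(e^4R)^{|\zeta|}$. If this last inequality holds at time $t$, it therefore holds on all of $[0,t]$, and then $U(t)\le(|\zeta|t)^{-1}$.

At a maximum of $k$, \eqref{e:k} gives $D_tk\le|\zeta|W|k-\pi j|$. Since $W$ is bounded on $[0,T]$, Gronwall's inequality gives $k\le\pi j$. The lower bound is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, except for \eqref{e:round}]
Translate so that $0\in\inte K_0$. By Propositions \ref{p:local} and \ref{p:unique}, there is a unique maximal classical solution, defined on some interval $[0,T_*)$.

Suppose that $T_*<\infty$ and that $R$ is bounded. A hull of capacity $R$ has diameter at most $4R$, so $\operatorname{dist}(0,\partial K_0)\le|\phi|\le4R$ on the boundary. Together with Lemma \ref{l:max}, this shows that the solution is $A$-controlled on $[0,T_*)$ for some $A$. Proposition \ref{p:apriori}, applied from the initial time $\max\{0,T_*-1\}$, bounds $h$ in $C^1$ up to $T_*$. By Proposition \ref{p:local} the solution extends past $T_*$, a contradiction.

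So $T_*=\infty$ or $R\to\infty$. By Jensen's inequality, $\frac d{dt}\log R=\langle\mu\rangle\ge R^{-\zeta}$. This shows that $R\to\infty$ in either case, and that $T_*<\infty$ if $\zeta<0$. If $\zeta\ge0$, then $\mu$ is bounded by Lemma \ref{l:max}(a). Then $R$ is bounded on bounded time intervals, so $T_*=\infty$.
\end{proof}

Fix $T_0=T_0(\zeta)\in(0,1]$ such that the disk solution of initial radius $5$ has radius at most $6$ at time $T_0$. Comparison with it (Lemma \ref{l:comparison}) gives the following.
\begin{equation}\label{e:T0}
\text{If a smooth hull $K_0$ lies in }\overline B(0,5),\text{ then }T_*>T_0\text{ and }K_{T_0}\subset\overline B(0,6).
\end{equation}

\section{Rough Initial Data}\label{s:rough}

When $|\zeta|<1$, the bounds \eqref{e:control} are generated from any initial shape.

\begin{lemma}\label{l:generate}
Let $|\zeta|<1$ and $0<t_1<T_0$. A classical solution on $[0,T_0]$ with $0\in\inte K_0$ and $1\le R\le6$ is $A$-controlled on $[t_1,T_0]$, with $A$ depending only on $\zeta$ and $t_1$.
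\end{lemma}

\begin{proof}
Constants in this proof depend only on $\zeta$ and $t_1$.

\emph{Step 1: extreme values force large dissipation.} Let $f$ be $h$ or $b$, let $x$ be a global maximum or minimum of $f$, and put $\lambda=|\Lambda f(x)|=\frac1\pi\int_\R|\delta_sf(x)|s^{-2}ds$. By the Schwarz formula,
\[
|L'(x+i\tau)|=\frac1\pi\left|\int_\R\frac{\delta_sf(x)}{(s-i\tau)^2}\,ds\right|\le\lambda,\qquad\tau>0 .
\]
Goluzin's inequality \cite[Chapter 4]{Duren} states that $|\log(\phi'(z)/R)|\le-\log(1-|z|^{-2})$ in $\Delta$. So $|L(x+i\tau)-\log R|\le\log(1+1/(2\tau))$. Taking $\tau=1/(1+\lambda)$, we get
\begin{equation}\label{e:extreme}
e^{|L(x)-\log R|}\le5(1+\lambda).
\end{equation}

\emph{Step 2: the first three bounds.} At a minimum of $h$, \eqref{e:hint} and \eqref{e:extreme} give $D_th\ge c\mu(1+\lambda)\ge ce^{-(1+\zeta)h}$. Hence $|\phi_t'|^{1+\zeta}\ge ct$. Using Lemma \ref{l:max}(b) when $\zeta<0$, we conclude that $|\phi'|\ge c$ and $\mu\le C$ on $[t_1/2,T_0]$. At a point of $\partial K_t$ closest to the origin the outer normal is radial, so $\min|\phi|$ grows with speed $V\ge c$ on this interval. Thus $c\le|\phi|\le24$ on $[t_1,T_0]$.

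\emph{Step 3: a bound for $b$.} Let $t\ge t_1/2$, let $x$ be a maximum of $|b|$, and let $\lambda=|\Lambda b(x)|$. By Lemma \ref{l:dirichlet} and \eqref{e:extreme},
\[
\int_\R\frac{(\delta_sh(x))^2}{s^2}\,ds=\int_\R\frac{(\delta_sb(x))^2}{s^2}\,ds\le2\pi\|b\|_\infty\lambda\le C(1+\lambda)^2 .
\]
We have $|\delta_s\mu|\le\|\mu\|_\infty\min\{1,|\delta_sh|\}$. Split the integral below at $|s|=(1+\lambda)^{-2}$, and use the Cauchy--Schwarz inequality on the inner part. This gives
\[
|u(x)|\le C\int_{-\pi}^\pi\frac{\min\{1,|\delta_sh(x)|\}}{|s|}\,ds\le C\log(2+\lambda).
\]
On the other hand, $\mu(x)\ge c(1+\lambda)^{-|\zeta|}$ by \eqref{e:extreme}. The equation for $b$ in \eqref{e:h}, and \eqref{e:extreme} once more, now yield
\[
\frac d{dt}\|b\|_\infty\le C-c(1+\lambda)^{1-|\zeta|}\le C-c\,e^{(1-|\zeta|)\|b\|_\infty}.
\]
So $\|b\|_\infty\le C$ on $[t_1,T_0]$, whatever its value at time $t_1/2$.

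\emph{Step 4: a bound for $k$.} By \eqref{e:relations}, $k=b+a$ with $a(x)=\re\Psi(x)-x$. We claim that $|k|<\pi/2$ at every global maximum or minimum of $a$. This gives $\|a\|_\infty\le\|b\|_\infty+\pi/2$, which finishes the proof.

The quotient $Q(w,w')=(\Psi(w)-\Psi(w'))/(w-w')$, extended by $\Psi'$ on the diagonal, is continuous and has no zeros on $\overline\HH\times\overline\HH$. It therefore has a continuous argument that equals $\im\ell$ on the diagonal. Let $x$ be a maximum of $a$. Then $\re Q(x,x')\ge1$ for all real $x'<x$. Choose $x'<x-2\sup|\Psi-w|$, and choose $\tau$ so large that $|\ell|<1/2$ on the line $\im w=\tau$. Then $\re Q>0$ along the three segments
\[
(x+i\tau,x+i\tau)\to(x+i\tau,x'+i\tau)\to(x,x')\to(x,x).
\]
The argument starts in $(-\pi/2,\pi/2)$, so it ends there, and $|k(x)|<\pi/2$. At a minimum of $a$ we argue in the same way with $x'>x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rough}, given Theorem \ref{t:main}]
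By translation and scaling, assume $0\in K_0$ and $R(0)=1$. For $0<\epsilon\le1/4$, let $\phi^\epsilon_t$ be the solution with initial map $\phi_0((1+\epsilon)z)$. Its initial hull is smooth, contains $K_0$ in its interior, and lies in $\overline B(0,5)$. By \eqref{e:T0}, it exists on $[0,T_0]$ with $1\le R^\epsilon\le6$.

Lemma \ref{l:generate} and Proposition \ref{p:apriori} bound all space derivatives of $h^\epsilon$, and so of $b^\epsilon=Hh^\epsilon$, on each interval $[t_1,T_0]$. The bounds do not depend on $\epsilon$ or $K_0$. The equation then bounds the time derivatives. Along a sequence $\epsilon\to0$, the maps $\phi^\epsilon$ converge in $C^\infty_{\mathrm{loc}}((0,T_0]\times\overline\Delta)$ to a solution $\phi$ that satisfies \eqref{e:universal}. By Hurwitz's theorem, each $\phi_t$ is univalent in $\Delta$ and omits $K_0$. By \eqref{e:sub} it is injective on $\overline\Delta$. So the solution is classical on $(0,T_0]$, and Theorem \ref{t:main} continues it.

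By Lemma \ref{l:comparison}, $R^\epsilon(t)$ is monotone in $\epsilon$. Hence $1\le R(t)\le R^\epsilon(t)$ for every $\epsilon$, and $R(t)\to1$ as $t\to0$. The maps $\phi_0^{-1}\circ\phi_t$ send $\Delta$ into itself, fix infinity, and have derivative $R(t)$ there. By normality and the Schwarz lemma they converge to the identity. Thus $\phi_t\to\phi_0$ locally uniformly. Uniqueness is Proposition \ref{p:unique}.
\end{proof}

\section{Convergence to a Circle}\label{s:circle}

We now prove \eqref{e:round}. Let $\zeta<1$, and let $K_0$ be smooth with $0\in\inte K_0$ and $K_0\subset B(0,r_0)$. Constants in this section may depend on the solution. Put
\[
\tau=\log R,\qquad\tilde h=h-\log R,\qquad\tilde\mu=e^{-\zeta\tilde h}.
\]
We first get convergence without a rate. It comes from Aleksandrov reflection, used as in the work of Chow and Gulliver on expanding hypersurfaces \cite{CG}.

\begin{lemma}\label{l:late}
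As $t\to T_*$ we have $\|\tilde h\|_{L^2}\to0$, and $\tilde h$ stays bounded in every $C^n$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:comparison}(b) to the perpendicular bisector of two points $q\neq q'$. It gives
\begin{equation}\label{e:bisector}
q\in K_t,\quad|q|^2-|q'|^2\ge2r_0|q-q'|\quad\Longrightarrow\quad q'\in K_t .
\end{equation}
This applies whenever $|q'|\le|q|-2r_0$, so $|\phi|$ oscillates by at most $2r_0$ on the boundary. Since $\langle\log|\phi|\rangle=\log R$, we get $\big||\phi|-R\big|\le2r_0$.

Suppose $R>3r_0$, let $q\in\partial K_t$, and let $e$ be a unit vector with $q\cdot e>r_0$. By \eqref{e:bisector}, $q-se\in K_t$ for small $s>0$. So the outer normal at $q$ has nonnegative inner product with every such $e$, and it makes an angle at most $\arcsin(r_0/|q|)$ with $q$. As $k$ is continuous with mean zero, $\|k\|_\infty\le\arcsin(r_0/(R-2r_0))\to0$. By \eqref{e:relations}, $\tilde h=-Hk+\log(|\phi|/R)$, and so $\tilde h\to0$ in $L^2$.

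Next, $\tilde h$ is bounded below. For $\zeta\ge0$ this is Lemma \ref{l:max}(a). For $\zeta<0$, Lemma \ref{l:max}(b) bounds $\tilde h$ from above, and so $\tilde\mu\to1$ in $L^1$. A minimum $x$ of $\tilde h$ is then also a minimum of $\tilde\mu$. If $\tilde\mu(x)\le1/2$, then \eqref{e:h} gives
\[
\frac d{d\tau}\min\tilde h\ge-\frac{\Lambda\tilde\mu(x)}{\langle\tilde\mu\rangle}-1\ge\frac1{\pi\langle\tilde\mu\rangle}\int_{1/10<|s|<1}\frac{\tilde\mu(x+s)-1/2}{s^2}\,ds-1 .
\]
The right hand side tends to $9/\pi-1>0$, uniformly in $x$. The lower bound follows.

Now let $t_1$ be close to $T_*$ and $R_1=R(t_1)$. By \eqref{e:T0}, the rescaled solution $R_1^{-1}\phi_{t_1+R_1^\zeta t}$ exists for $0\le t\le T_0$, with capacity in $[1,6]$. By the bounds above it is $A$-controlled, with $A$ independent of $t_1$. Proposition \ref{p:apriori} bounds $\|\tilde h\|_{C^n}$ at the time $t_1+R_1^\zeta T_0$. This time lies in $(t_1,T_*)$ and depends continuously on $t_1$, so it takes all values close to $T_*$.
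\end{proof}

\begin{proof}[Proof of \eqref{e:round}]
By \eqref{e:h}, and since $\langle\tilde h\rangle=0$,
\[
\partial_\tau\tilde h=\frac{\tilde\mu-\tilde\mu\Lambda\tilde h-\Lambda\tilde\mu-(H\tilde\mu)\partial_x\tilde h}{\langle\tilde\mu\rangle}-1=-(1-\zeta)\Lambda\tilde h-\zeta\tilde h+\mathcal Q,
\]
where $\mathcal Q$ is at least quadratic in $\tilde h$. By Lemma \ref{l:late} and interpolation,
\[
\|\mathcal Q\|_{H^n}\le C_n\|\tilde h\|_{H^{n+1}}^2\le C_n\|\tilde h\|_{L^2}^{3/2}.
\]
Since $\phi'/R=1+O(z^{-2})$, the function $\tilde h$ has only Fourier modes $|j|\ge2$, and hence so does $\mathcal Q$. On these modes $(1-\zeta)|j|+\zeta\ge2-\zeta$. Thus
\[
\frac d{d\tau}\|\tilde h\|_{L^2}\le-(2-\zeta)\|\tilde h\|_{L^2}+C\|\tilde h\|_{L^2}^{3/2}.
\]
As $\|\tilde h\|_{L^2}\to0$, we get $\|\tilde h\|_{L^2}\le Ce^{-\frac34(2-\zeta)\tau}$, and therefore $\|\mathcal Q\|_{H^n}\le C_ne^{-\frac98(2-\zeta)\tau}$. Duhamel's formula now gives $\|\tilde h\|_{H^n}\le C_nR^{\zeta-2}$ for all $n$.

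Write $\phi_t=Rz+a_0(t)+O(1/z)$. Since $\phi'=Re^{\tilde h+iH\tilde h}$ on the boundary, we have shown that $\phi_t-Rz-a_0(t)=O(R^{\zeta-1})$ in every $C^n(\partial\Delta)$. Comparing constant terms in \eqref{e:HL}, and using again that $\tilde h$ has no first Fourier mode,
\[
\left|\frac{da_0}{d\tau}\right|=2R\,\frac{|\langle e^{-ix}\tilde\mu\rangle|}{\langle\tilde\mu\rangle}\le CR\|\tilde h\|_{L^2}^2\le CR^{2\zeta-3}.
\]
So $a_0$ converges to a limit $a_\infty$ with error $O(R^{2\zeta-3})$. This proves \eqref{e:round}, and completes the proofs of Theorems \ref{t:main} and \ref{t:rough}.
\end{proof}

\appendix

\section{Local Existence and Higher Regularity}

For $\nu\ge0$, consider the equation for $h$ with an added viscosity,
\begin{equation}\label{e:viscous}
\partial_th=\nu\partial_x^2h-u\,\partial_xh-\mu\Lambda h-\Lambda\mu+\mu,\qquad\mu=e^{-\zeta h},\quad u=H\mu .
\end{equation}

\begin{lemma}\label{l:energy}
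Let $h$ be a smooth periodic solution of \eqref{e:viscous} on $[0,T]$ with $\|h(t)\|_{C^\alpha}\le B$, where $0<\alpha<1$. Let $n\ge1$ and $Y=\|\partial_x^nh\|_{L^2}^2$. Then
\[
Y'\le C-cY^{1+1/(2n)},
\]
with constants depending only on $\zeta,\alpha,B,n$. In particular $Y(t)\le\max\{Y(0),C\}$ and $Y(t)\le C(1+t^{-2n})$.
\end{lemma}

\begin{proof}
Put $f=\partial_x^nh$ and $X=\|\Lambda^{1/2}f\|_{L^2}$. Differentiate \eqref{e:viscous} $n$ times and integrate against $f$. The viscous term is nonpositive, and $|\int f\,\partial_x^n\mu|\le CY$ by Moser's inequality. Write $\partial_x^n\mu=-\zeta\mu f+E$, where $E$ is $\mu$ times a sum of products of at least two derivatives of $h$. The terms containing $n+1$ derivatives of $h$ add up to
\[
-\int uf\,\partial_xf-(1-\zeta)\int\mu f\Lambda f=\frac\zeta2\int f^2\Lambda\mu-\frac{1-\zeta}{2\pi}\int\mu(x)\int_\R\frac{(\delta_sf(x))^2}{s^2}\,ds\,dx .
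\]
The last term is at most $-cX^2$. All the other terms are constant multiples of
\[
\int f\,(H\partial_x^j\mu)\,\partial_x^{n+1-j}h,\qquad\int f\,(\partial_x^j\mu)\,H\partial_x^{n+1-j}h,\qquad\int f\,H\partial_xE,\qquad1\le j\le n .
\]
By H\"older's inequality and the $L^p$ boundedness of $H$, each is bounded by a sum of products
\begin{equation}\label{e:products}
C\prod_{i=1}^l\|\partial_x^{j_i}h\|_{L^{(2n+1)/j_i}},\qquad l\ge3,\quad1\le j_i\le n,\quad\sum_ij_i=2n+1 .
\end{equation}
We use the Gagliardo--Nirenberg inequality (see \cite{BM})
\[
\|\partial_x^jg\|_{L^{(2n+1)/j}}\le C\|g\|_{L^\infty}^{1-\theta}\|\Lambda^{n+1/2}g\|_{L^2}^\theta,\qquad\theta=\frac{2j}{2n+1},\quad 1\le j\le n.
\]
Apply it to the difference between $h$ and its mollification at scale $\epsilon<1$. This gives
\[
\|\partial_x^jh\|_{L^{(2n+1)/j}}\le C_\epsilon+C\epsilon^{\alpha(1-\theta)}X^\theta .
\]
The exponents $\theta$ in \eqref{e:products} sum to $2$, and $l\ge3$. So each product is at most $C\epsilon^\alpha X^2+C_\epsilon(1+X^{4n/(2n+1)})$. By interpolation, also $Y\le CX^{4n/(2n+1)}$. Fixing $\epsilon$ small, we get $Y'\le C-cX^2$, and the lemma follows.
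\end{proof}

\begin{proposition}\label{p:local}
Every smooth hull is the initial value of a classical solution on some interval $[0,T]$, $T>0$. A classical solution on a bounded interval $[0,T)$ with $\sup_t\|h(t)\|_{C^1}<\infty$ extends classically past $T$.
\end{proposition}

\begin{proof}
Let $h_0=\log|\phi_0'|$. For $\nu>0$, \eqref{e:viscous} is a semilinear heat equation whose nonlinearity is locally Lipschitz from $H^n$ to $H^{n-1}$ for every $n\ge1$. It has a smooth local solution, which by Lemma \ref{l:energy} continues as long as its $H^1$ norm is bounded. While $\|h\|_{H^1}\le\|h_0\|_{H^1}+1$, the lemma applies with $\alpha=1/2$, and $\frac d{dt}\langle h\rangle=\langle\mu\rangle$ is bounded. So this inequality persists for a time independent of $\nu$, during which all Sobolev norms are bounded uniformly in $\nu$. Letting $\nu\to0$ along a subsequence gives a smooth solution with $\nu=0$.

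To recover $\phi$, let $L\in\mathcal A$ have real part $h$ and be real at $i\infty$, and define $p$ and $P$ from $\mu$ as before. The two sides of \eqref{e:L} lie in $\mathcal A$, have the same real part on $\R$, and are real at $i\infty$. So they are equal. In the variable $z$, this says that $\psi=e^L$ solves $\partial_t\psi=\partial_z(zp\psi)$. Hence
\[
\phi_t=\phi_0+\int_0^tzp_s\psi_s\,ds
\]
has derivative $\psi_t\ne0$ and solves \eqref{e:HL}. The derivation of \eqref{e:sub} did not use univalence, and it shows that $\phi_t$ is injective on $\overline\Delta$.

In the second statement, Lemma \ref{l:energy} bounds all derivatives of $h$, so $h$ extends smoothly to $[0,T]$. We restart \eqref{e:viscous} from $h(T)$ and recover $\phi$ as above.
\end{proof}

\section{Comparison and Uniqueness}

\begin{lemma}\label{l:comparison}
Let $K_t$ and $\tilde K_t$ be classical solutions on $[0,T)$.
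\begin{enumerate}
\item[(a)] If $\tilde K_0\subset K_0$, then $\tilde K_t\subset K_t$ for all $t$.
\item[(b)] Let $\Pi$ be an open half plane containing $K_0$, and let $K_t^*$ be the reflection of $K_t$ in $\partial\Pi$. Then $K_t^*\cap\Pi\subset K_t$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) put $\Pi=\C$, and in case (b) put $\tilde K_t=K_t^*$. Let $\epsilon>0$ and $\hat K_t=K_{\epsilon+(1+\epsilon)t}$. It suffices to show that $\tilde K_t\cap\overline\Pi\subset\inte\hat K_t$ as long as both are defined, and then to let $\epsilon\to0$.

This inclusion holds at $t=0$. At a first time when it fails, $\tilde K_t\cap\overline\Pi\subset\hat K_t$, and some point $q\in\tilde K_t\cap\overline\Pi$ lies on $\partial\hat K_t$. We have $q\in\Pi$, because $\tilde K_t\cap\partial\Pi=K_t\cap\partial\Pi\subset\inte\hat K_t$. So the two boundaries are tangent at $q$.

Let $\tilde G$ and $\hat G$ be the Green functions of the two exteriors, extended by zero. Their difference $\tilde G-\hat G$ is bounded and harmonic in $\Pi\setminus\hat K_t$. It is nonnegative on $\partial\hat K_t$, and also on $\partial\Pi$, where $\tilde G=G_t\ge\hat G$. So it is nonnegative throughout, and $|\nabla\tilde G(q)|\ge|\nabla\hat G(q)|$. By \eqref{e:speed}, the normal speeds at $q$ satisfy
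\[
|\nabla\tilde G(q)|^{\zeta-1}<(1+\epsilon)|\nabla\hat G(q)|^{\zeta-1}.
\]
The inner boundary is thus strictly slower than the outer one, which is impossible at a first contact.
\end{proof}

\begin{proposition}\label{p:unique}
Let $K_0$ be any hull. Two classical solutions on $(0,T)$ whose maps converge locally uniformly to $\phi_0$ as $t\to0$ are equal.
\end{proposition}

\begin{proof}
Call the solutions $K_t$ and $\tilde K_t$. Both families increase, so Carath\'eodory's kernel theorem gives $\bigcap_{t>0}K_t=\bigcap_{t>0}\tilde K_t=K_0$. Fix $t\in(0,T)$ and $0<s<T-t$. By \eqref{e:sub}, $K_0\subset\inte K_s$. By compactness, $\tilde K_\epsilon\subset K_s$ for some $\epsilon\in(0,s)$. Lemma \ref{l:comparison} gives $\tilde K_t\subset\tilde K_{t+\epsilon}\subset K_{t+s}$. Letting $s\to0$ we get $\tilde K_t\subset K_t$, and the reverse inclusion follows by symmetry.
\end{proof}

\end{document}
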